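# Controllability of the water waves system by a vertical motion of the bottom

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study periodic gravity water waves above a rigid flat bottom that can be moved vertically. The only control is the acceleration of the bottom, which is one real function of time. For smooth data of any size, and in any prescribed time, we determine the closure of the reachable set: it consists of all the states that have the momentum and the symmetries of the initial state. This holds without restriction for two-dimensional waves, and for almost every period lattice or rectangular tank in higher dimension. The Taylor sign condition holds throughout the motion. In particular, every smooth wave can be kept from breaking for all time.

## 1. Introduction

Waves are usually produced, or calmed, by moving a solid boundary, and one would like to know which waves can be obtained in this way.

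For the nonlinear equations, the available results concern small waves and controls with infinitely many degrees of freedom. Alazard, Baldi and Han-Kwan [3] proved the local exact controllability of two-dimensional gravity-capillary waves by a pressure applied on the free surface. Their theorem was extended by Zhu [20] and by Haus and Pasquali [15]. These works rely on surface tension. For pure gravity waves, there are results on the linearized equations [19, 14] and an observability inequality due to Alazard [2]. The problem in which the whole container is moved has mostly been studied for the shallow water equations. It was raised by Dubois, Petit and Rouchon [13], and Coron [10] proved local controllability in large time by horizontal motions.

Our starting point is the paper [5] of Alazard, Burq and Zuily. They solve the Cauchy problem in analytic spaces with a source term on the bottom, with the aim of describing the states that can be reached by acting there. Their theorem also shows why this is difficult: a small source reaches the free surface only through an analytic smoothing operator.

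We consider here the simplest action on the bottom, a rigid vertical translation, as in Faraday's experiment (see Benjamin and Ursell [9]). It has no effect on the system linearized at rest. We show that it nevertheless controls the nonlinear system globally and in arbitrarily small time.

Let $\mathbf T=\mathbf R^d/\mathcal L$ be a flat torus, and let $h>0$ and $g_0>0$. Suppose that the bottom is at height $-h+\beta(t)$. The normal velocity on the bottom, denoted by $b$ in [5], is then $\beta'(t)$; unlike in [5], it is imposed on the displaced bottom. In the frame of the bottom the fluid occupies $\{-h<y<\eta(t,x)\}$ and feels the gravity $g(t)=g_0+\beta''(t)$. The equations are

$$
\partial_t\eta=G(\eta)\psi,\qquad \partial_t\psi+g(t)\eta+Q(\eta,\psi)=0, \tag{1.1}
$$

$$
Q(\eta,\psi)=\frac12|\nabla\psi|^2-\frac{(\nabla\eta\cdot\nabla\psi+G(\eta)\psi)^2}{2(1+|\nabla\eta|^2)}.
$$

Here $G(\eta)\psi=(\partial_y\phi-\nabla\eta\cdot\nabla_x\phi)|_{y=\eta}$, where $\phi$ is harmonic in the fluid, $\phi|_{y=\eta}=\psi$ and $\partial_y\phi|_{y=-h}=0$. The second equation is understood modulo functions of $t$.

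Let $\mathcal E$ be the Fréchet space of pairs of real $C^\infty$ functions on $\mathbf T$ with mean zero. A *state* is an element of the open set
$$\mathcal U=\{(\eta,\psi)\in\mathcal E:\ \eta>-h\}.$$
For $u_0\in\mathcal U$, let $\mathcal R_T(u_0)$ be the set of values at time $T$ of the smooth solutions of (1.1) starting from $u_0$, as $g$ ranges over the **positive** functions in $C^\infty([0,T])$ that equal $g_0$ near $0$ and $T$.

### 1.1. The reachable set

There are two obvious obstructions to controllability. The momentum
$$\mathcal M(u)=\int_{\mathbf T}\eta\nabla\psi\,dx$$
is conserved for every $g$. By uniqueness, so is the group $\operatorname{Sym}(u)$ of the maps $x\mapsto\pm x+x_0$ that leave $u$ invariant.

Our main result says that there is no other obstruction. Let $\mathcal L^*=\{k:k\cdot\mathcal L\subset2\pi\mathbf Z\}$, and consider the assumption
$$
k,l\in\mathcal L^*,\quad |k|=|l|\quad\Longrightarrow\quad l=\pm k. \tag{H}
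$$
It always holds if $d=1$, and it holds for almost every lattice if $d\ge2$.

**Theorem 1.1.** *Assume (H). For every $T>0$ and every $u_0\in\mathcal U$, the closure of $\mathcal R_T(u_0)$ in $\mathcal U$, for the $C^\infty$ topology, is*
$$
\big\{u_1\in\mathcal U:\ \mathcal M(u_1)=\mathcal M(u_0),\ \operatorname{Sym}(u_1)\supset\operatorname{Sym}(u_0)\big\}.
$$

In particular $\mathcal R_T(u_0)$ is never empty. Applying this on each interval $[n,n+1]$ gives the following.

**Corollary 1.2.** *Assume (H). For every $u_0\in\mathcal U$ there is a smooth positive $g$ on $[0,\infty)$ for which the solution of (1.1) is global, and its free surface remains a smooth graph.*

**Remark 1.3.**

(i) No smallness is assumed. Any wave with zero momentum can be brought arbitrarily close to rest. Conversely, an arbitrarily small disturbance with zero momentum and no symmetry can be brought arbitrarily close to any wave with zero momentum.

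(ii) Since $g>0$, the Taylor coefficient is positive, and the controlled solution is unique and stable (Section 2).

(iii) For $u_0\ne0$ the closure cannot be omitted, for the reason found by Ball, Marsden and Slemrod [7]. Indeed, the estimates of Section 2 place $\mathcal R_T(u_0)$ in a countable union of compact sets.

(iv) The controls are large, and we do not prescribe the final position or velocity of the bottom. The square torus in dimension $d\ge2$ does not satisfy (H) and is not covered.

### 1.2. Rectangular tanks

By reflection (see [4]), waves in the tank $\prod_j(0,l_j)$ correspond to states on $\prod_j\mathbf R/2l_j\mathbf Z$ that are even in each variable. We call them *tank states*.

**Theorem 1.4.** *Assume that $l_1^{-2},\dots,l_d^{-2}$ are linearly independent over $\mathbf Q$. For every $T>0$ and every tank state $u_0$, the closure of $\mathcal R_T(u_0)$ in $\mathcal U$ is the set of tank states that are invariant under all the translations leaving $u_0$ invariant.*

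### 1.3. Organization of the paper

After a change of time, an increasing gravity acts as a friction. Section 2 contains energy estimates that keep track of $g$.

In Section 3 we let $g$ increase so fast that the surface follows the one-phase Muskat flow, which flattens any graph. Relaxation to Darcy's law under strong friction is a classical idea; see for instance [11]. The regularity of the Muskat flow is proved in Appendix A, by adapting to finite depth the approach of Alazard and Koch [6].

In Section 4 we let $g$ tend to infinity more slowly. The rescaled solution then converges to a solution of the linear equation. A similar use of a control to contract time appears in the work of Beauchard and Pozzoli [8] on Schrödinger equations.

In Section 5 we construct two operations at infinite gravity. Parametric resonance acts on each Fourier mode by any element of $SL_2(\mathbf R)$. A short return to finite gravity couples three chosen modes.

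In Section 6 we combine these operations, by a saturation argument in the spirit of Agrachev and Sarychev [1]. The target is then reached by running the first two stages backward.

## 2. Energy estimates

We write $\|\cdot\|_r$ for the norm of $H^r(\mathbf T)$. In Sections 2 to 4, $|f|$ denotes the $H^{1/2}$ norm of a function $f$ minus its mean. From now on a *control* is a positive piecewise smooth function $g$.

### 2.1. The Dirichlet–Neumann operator

For $u=(\eta,\psi)$ set $\mathcal G(u)=G(\eta)\psi$ and
$$
B=\frac{G(\eta)\psi+\nabla\eta\cdot\nabla\psi}{1+|\nabla\eta|^2},\qquad V=\nabla\psi-B\nabla\eta .
$$
The following facts are classical; see Lannes [17] and [18, Chapter 3]. They are stated there on $\mathbf R^d$, and the proofs on a torus are the same.

**Lemma 2.1.** *Let $\sigma>d/2+2$. The following hold, with uniform bounds when $\|\eta\|_{\sigma+1}$ and $1/\min(\eta+h)$ are bounded.*

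*(i) For $1/2\le r\le\sigma$, the map $\eta\mapsto G(\eta)$ is smooth from $H^{\sigma+1}$ to $\mathcal L(H^r,H^{r-1})$.*

*(ii) For $v=(\zeta,\chi)$ and $\omega=\chi-B\zeta$,*
$$d\mathcal G(u)v=G(\eta)\omega-\operatorname{div}(V\zeta). \tag{2.1}$$

*(iii) $G(\eta)$ is symmetric and $(G(\eta)f,f)\asymp|f|^2$. For every vector field $W$,*
$$|(G(\eta)f,W\cdot\nabla f)|\le C\|W\|_\sigma|f|^2.$$

Differentiating the formula for $Q$ gives
$$
dQ(u)v+B\,d\mathcal G(u)v=V\cdot(\nabla\chi-B\nabla\zeta). \tag{2.2}
$$
Fix $\sigma_0=d+10$ and $N_0=2\sigma_0+4$. By (2.1) and (2.2), $d\mathcal G(u)$ and $dQ(u)$ are smooth functions of $u\in H^{\sigma_0}$ with values in $\mathcal L(H^r,H^{r-1})$ for $r=1,2$.

Along a solution, the Taylor coefficient $a=g+\partial_tB+V\cdot\nabla B$ has the form
$$
a=g\,a_0(\eta)+a_2(\eta,\psi),\qquad a_0=\frac{1-G(\eta)\eta}{1+|\nabla\eta|^2},
$$
where $a_2$ is quadratic in $\psi$. Both terms have a sign.

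- We have $a_0=-\partial_yP|_{y=\eta}$, where $P$ is harmonic, $P|_{y=\eta}=0$ and $\partial_yP|_{y=-h}=-1$. Hence $a_0>0$ by Hopf's lemma. By compactness, $a_0$ is bounded below when $\|\eta\|_{\sigma_0}$ and $1/\min(\eta+h)$ are bounded.
- The term $a_2$ is the Taylor coefficient without gravity. The corresponding pressure is superharmonic, vanishes on the surface and has zero normal derivative on the bottom. Hence $a_2\ge0$.

### 2.2. The linearized system

Let $N\ge N_0$, let $u$ be a smooth solution, and set
$$p=\|\eta\|_{N-2},\qquad q=\|\psi\|_{N-2},\qquad \rho=p+q/\sqrt g.$$
In this subsection we assume $\rho\le M$ and $\eta+h\ge1/M$. Constants depend on $N$ and $M$, **but not on $g$**.

Let $v=(\zeta,\chi)$ take values in $\mathcal E$ and solve
$$\partial_t\zeta-d\mathcal G(u)v=r_1,\qquad \partial_t\chi+g\zeta+dQ(u)v=r_2.$$
By (2.1) and (2.2), the good unknown $\omega=\chi-B\zeta$ satisfies
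$$
\partial_t\zeta+\operatorname{div}(V\zeta)-G(\eta)\omega=f_1,\qquad \partial_t\omega+V\cdot\nabla\omega+a\zeta=f_2, \tag{2.3}
$$
with $f_1=r_1$ and $f_2=r_2-Br_1$. Set
$$
\mathcal P=\int a\zeta^2,\qquad \mathcal K=(G(\eta)\omega,\omega),\qquad \mathcal I=\int\zeta\omega,\qquad E=\frac{\mathcal P+\mathcal K}{g}\asymp\|\zeta\|_0^2+\frac{|\omega|^2}{g}.
$$
The equations give $\partial_ta=g'a_0+O(gq)$ in $L^\infty$, and $\partial_t\eta=O(q)$ in $H^{\sigma_0}$. Using Lemma 2.1 and integrating by parts, we obtain
$$
\frac d{dt}(\mathcal P+\mathcal K)=g'\!\int a_0\zeta^2+O\big(qgE+g\|\zeta\|_0\|f_1\|_0+|\omega||f_2|\big), \tag{2.4}
$$
$$
\frac d{dt}\mathcal I=\mathcal K-\mathcal P+O\big(|\omega|\|f_1\|_0+\|\zeta\|_0|f_2|\big). \tag{2.5}
$$
We apply these identities to derivatives and to differences of solutions.

**Lemma 2.2.** *Set $\omega_\alpha=\partial^\alpha\psi-B\partial^\alpha\eta$, $X=\|\eta\|_N$ and $Y=\sum_{|\alpha|=N}|\omega_\alpha|$. Then $\|\psi\|_N\le C(Y+qX)$. Moreover, for $v=\partial^\alpha u$ with $|\alpha|=N$,*
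$$
\|f_1\|_0\le C(pY+qX),\qquad |f_2|\le Cq(Y+qX). \tag{2.6}
$$

*Proof.* The first bound follows from the definition of $\omega_\alpha$. By the chain rule, $r_1$ and $-r_2$ are the same linear combination of the terms
$$d^j\mathcal G(u)(\partial^{\beta_1}u,\dots,\partial^{\beta_j}u)\quad\text{and}\quad d^jQ(u)(\partial^{\beta_1}u,\dots,\partial^{\beta_j}u)$$
respectively, where $j\ge2$ and $|\beta_1|\ge|\beta_i|\ge1$. For $i\ge2$ we have $|\beta_i|+\sigma_0\le N-2$.

Since $\mathcal G$ is linear in $\psi$, the first term is $O(p\|\psi\|_N+qX)$ in $L^2$. This gives the bound for $f_1$. If $|\beta_1|\le N-2$, the same bound holds in $H^1$. In that case, since $Q$ is quadratic in $\psi$, the second term is $O(q\|\psi\|_N+q^2X)$ in $H^1$.

The remaining terms of $f_2$ are $(d^2Q+B\,d^2\mathcal G)(\partial^\beta u,\partial_iu)$ with $|\beta|=N-1$. Differentiating (2.2) in the direction $\partial_iu$ and using (2.1), we find that they equal
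$$
\partial_iV\cdot(\nabla\omega_\beta+\partial^\beta\eta\,\nabla B)-\partial_iB\,\big(G(\eta)\omega_\beta-\partial^\beta\eta\operatorname{div}V\big).
$$
Since $\partial_j\omega_\beta=\omega_{\beta+e_j}-\partial_jB\,\partial^\beta\eta$, this is $O(q(Y+qX))$ in $H^{1/2}$. ∎

When $v=\partial^\alpha u$, we sum $\mathcal P,\mathcal K,\mathcal I,E$ over $|\alpha|=N$. Then $E\asymp X^2+Y^2/g$, and (2.6) gives
$$
g^{-1/2}\|f_1\|_0+g^{-1}|f_2|\le C\rho\sqrt E. \tag{2.7}
$$

Now let $\tilde u$ be a second solution with the same control and the same bounds, and let $v=\tilde u-u$. Then (2.7) holds with $\rho+\tilde\rho$ in place of $\rho$. Indeed, put $v^\sharp=(\zeta,\chi/\sqrt g)$. By homogeneity in $\psi$, Taylor's formula and interpolation, the left side is at most
$$C\|v^\sharp\|_{\sigma_0}^2\le C\|v^\sharp\|_{2\sigma_0}\|v^\sharp\|_0\le C(\rho+\tilde\rho)\sqrt E.$$

### 2.3. The Cauchy problem

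**Proposition 2.3.** *For every control and every $u_0\in\mathcal U$, the system (1.1) has a unique maximal solution that is continuous with values in $\mathcal U$. It can be continued as long as $\|u\|_{N_0}$ and $1/\min(\eta+h)$ remain bounded.*

*Suppose that it exists on $[0,T]$. Let $u_0^j\to u_0$ in $\mathcal U$ and $g_j\to g$ in $L^1$, with $\log g_j$ bounded in $BV$. Then for large $j$ the corresponding solutions exist on $[0,T]$, and they converge to $u$ in $\mathcal U$, uniformly in time.*

*Proof.* For constant $g$, local existence of smooth solutions is classical [17, 4]. It extends at once to step functions.

While $\log g$ is bounded, (2.4) and (2.7) give $|dE|\le CE\,(dt+|dg|)$, and this remains true across jumps of $g$. Take first $N=N_0$. Since $\|\partial_tu\|_{N_0-2}$ is controlled by $\|u\|_{N_0}$, we get a uniform bound on a short time interval. The length of this interval depends only on $\|u_0\|_{N_0+1}$, the minimal depth and $\|\log g\|_{BV}$. The constant at order $N$ involves only the $H^{N-2}$ norm, so all higher norms are then bounded by induction.

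Approximating $g$ by step functions and using Ascoli's theorem gives existence, and the same bounds give the continuation criterion. The estimate for differences gives uniqueness, forward and backward. The last assertion follows from compactness and uniqueness on successive intervals of fixed length. ∎

## 3. Flattening of the free surface

**Proposition 3.1.** *Let $u_0\in\mathcal U$, $n\ge N_0$ and $\delta>0$. There are $t_1<\delta$ and a control on $[0,t_1]$ such that the solution exists on $[0,t_1]$ and*
$$
g(t_1)>1/\delta,\qquad \|\eta(t_1)\|_n+g(t_1)^{-1/2}\|\psi(t_1)\|_n<\delta .
$$

*Proof.* For $0\le t<\varepsilon\le1$ set
$$
g=\frac{\varepsilon}{(\varepsilon-t)^2},\qquad \kappa=\frac\varepsilon{\varepsilon-t},\qquad \tau=\varepsilon\log\kappa,\qquad \varphi=\frac\psi\kappa .
$$
Then $\kappa^2=\varepsilon g$, $d\tau=\kappa\,dt$ and $g'/g^2=2/\kappa$. The variable $\tau$ ranges over $[0,\infty)$, and (1.1) becomes
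$$
\partial_\tau\eta=G(\eta)\varphi,\qquad \varepsilon\big(\partial_\tau\varphi+Q(\eta,\varphi)\big)+\varphi+\eta=0,\qquad(\eta,\varphi)|_{\tau=0}=u_0. \tag{3.1}
$$
The formal limit as $\varepsilon\to0$ is the Muskat equation
$$\partial_\tau\eta+G(\eta)\eta=0. \tag{3.2}$$

**Step 1: uniform estimates.** Let $h_0=\min(\eta_0+h)$, $M>\|\eta_0\|_n$ and $\tau_*\ge1$. Let $\tau_\varepsilon\le\tau_*$ be the largest time up to which
$$
\|\eta\|_n\le M,\qquad \|\varphi\|_n\le M+\|\psi_0\|_n+1,\qquad \eta+h\ge h_0/2. \tag{3.3}
$$
We use Section 2.2 with $N=n+2$. On $[0,\tau_\varepsilon]$ we have $q\le C\kappa\le C\sqrt g$. By (2.4), (2.6) and the inequality $a_2\ge0$,
$$
\frac{dE}{dt}\le-\frac{g'}{g^2}\mathcal K+C\kappa E+CXY\le-\frac c\kappa Y^2+C\kappa E+CXY\le C'\kappa E.
$$
Thus $dE/d\tau\le C'E$. Since $E(0)$ is bounded independently of $\varepsilon$, we get
$$
\|\eta\|_{n+2}+\sqrt\varepsilon\,\|\varphi\|_{n+2}\le C\quad\text{on }[0,\tau_\varepsilon]. \tag{3.4}
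$$

**Step 2: passing to the limit.** By (3.3) and (3.4),
$$\varepsilon\|Q(\eta,\varphi)\|_n\le C\varepsilon\|\varphi\|_{n+1}^2\le C\varepsilon\|\varphi\|_n\|\varphi\|_{n+2}\le C\sqrt\varepsilon.$$
Hence, in $H^n$,
$$
\varphi(\tau)=e^{-\tau/\varepsilon}\psi_0-\frac1\varepsilon\int_0^\tau e^{-(\tau-\tau')/\varepsilon}\eta(\tau')\,d\tau'+O(\sqrt\varepsilon). \tag{3.5}
$$
In particular, the second inequality in (3.3) is strict for small $\varepsilon$.

The derivative $\partial_\tau\eta$ is bounded in $H^{n-2}$. Extend $\eta$ by a constant in time after $\tau_\varepsilon$. By (3.4), these functions are equicontinuous and relatively compact in $C([0,\tau_*];H^n)$. Along a subsequence, $\tau_\varepsilon\to\bar\tau$ and $\eta\to\bar\eta$. By (3.5), $\bar\eta$ solves (3.2) on $[0,\bar\tau]$.

By Lemma A.1, $\bar\eta+h\ge h_0$, so the third inequality in (3.3) is also strict along this subsequence. Therefore
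$$
\bar\tau=\tau_*\quad\text{or}\quad\|\bar\eta(\bar\tau)\|_n=M. \tag{3.6}
$$

**Step 3: choice of the parameters.** First take $M=M_0:=\|\eta_0\|_n+1$ and $\tau_*=1$. By equicontinuity there is $\tau_0>0$ such that $\tau_\varepsilon\ge\tau_0$ for all small $\varepsilon$.

The solutions of (3.1) do not depend on $M$ or $\tau_*$. So for any $M\ge M_0$ and $\tau_*\ge1$, the limit satisfies, on $[0,\tau_0]$,
$$\|\bar\eta\|_n\le M_0,\qquad 1+\partial_\tau\bar\eta\ge a_0(\bar\eta)\ge c.$$
Lemma A.1 then gives
$$
\|\bar\eta(\tau)\|_{n+1}\le M_1,\qquad\|\bar\eta(\tau)\|_0\le Ce^{-c\tau}\qquad(\tau_0\le\tau\le\bar\tau),
$$
with constants independent of $M$ and $\tau_*$.

Now take $M>\max(M_0,M_1)$. By (3.6), $\bar\tau=\tau_*$. By interpolation, $\|\bar\eta(\tau_*)\|_n<\delta/2$ if $\tau_*$ is large. We stop at $\tau=\tau_\varepsilon$, with $\varepsilon$ small in the subsequence. The conclusion follows from $t<\varepsilon$, $g\ge1/\varepsilon$ and $\psi/\sqrt g=\sqrt\varepsilon\,\varphi$. ∎

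## 4. The weakly nonlinear regime

For a continuous control, introduce
$$
\mu=g^{-1/4},\qquad dt=\mu^2ds,\qquad \gamma=-2\,\partial_s\log\mu,\qquad u=\mathcal S_\mu w:=(\mu w_1,\,w_2/\mu).
$$
Then $\mathcal M(w)=\mathcal M(u)$, and (1.1) becomes
$$
\partial_sw_1=\tfrac\gamma2w_1+G(\mu w_1)w_2,\qquad \partial_sw_2=-\tfrac\gamma2w_2-w_1-\mu\,Q(\mu w_1,w_2). \tag{4.1}
$$
Conversely, a piecewise smooth function $\gamma$ and a value $\mu(0)>0$ define a control. Its duration is $\int\mu^2\,ds$.

For a functional $H$, let $\mathcal X_H=(\delta H/\delta\psi,\,-\delta H/\delta\eta)$ be its Hamiltonian vector field. By (2.1), the right side of (4.1) is
$$A_\gamma w+\mu\,\mathcal X_{H_3}(w)+O(\mu^2w^3),$$
where
$$
A_\gamma=\begin{pmatrix}\gamma/2&G(0)\\-1&-\gamma/2\end{pmatrix},\qquad H_3(\eta,\psi)=\frac12\int\eta\big(|\nabla\psi|^2-(G(0)\psi)^2\big),
$$
and $G(0)=|D|\tanh(h|D|)$.

Let $L(s,s')$ be the propagator of $\partial_sw=A_{\gamma(s)}w$. It acts on the $k$-th Fourier coefficient by a matrix in $SL_2(\mathbf R)$ that depends only on $|k|$. It is therefore symplectic, and it preserves $\mathcal M$.

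**Proposition 4.1.** *There is $\gamma_0>0$, and for each $K$ there is $\delta_0>0$, with the following property. Let $I\ni0$ be an interval, possibly unbounded, on which $|\gamma|\le\gamma_0$ and $\gamma$ has total variation at most $K$. Set $\bar\mu=\sup_I\mu+\int_I\mu\,ds$.*

*Then $L(s,s')$ is bounded from $H^{r+1}$ to $H^r$ for every $r$, uniformly in $s,s'\in I$. If $s_0\in I$ and*
$$\bar\mu\|w(s_0)\|_{N_0+1}\le\delta_0,$$
*then the solution of (4.1) exists on $I$. Moreover, for every $N\ge N_0$ there is $N'$ such that the following hold.*

*(i) $\|w(s)\|_N\le C\|w(s_0)\|_{N+1}$.*

*(ii) Two such solutions satisfy $\|(w-\tilde w)(s)\|_0\le C\|(w-\tilde w)(s')\|_1$ for all $s,s'\in I$.*

*(iii) The function $z(s)=L(0,s)w(s)$ satisfies $\|\partial_sz\|_N\le C\mu\|z(s_0)\|_{N'}^2$ and*
$$
\big\|z(s)-z(s_0)-\mathcal X_{\mathcal H}(z(s_0))\big\|_N\le C\bar\mu^2\|z(s_0)\|_{N'}^3,\qquad \mathcal H=\int_{s_0}^s\mu(s')\,H_3\circ L(s',0)\,ds'.
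$$

*The constants depend only on $N$, $K$ and an upper bound for $\bar\mu\|w(s_0)\|_{N'}$. In (i), one may take $N'=N+1$.*

*Proof.* With the notation of Section 2.2, consider the modified action
$$
J=g^{-1/2}(\mathcal P+\mathcal K)+\gamma\,\mathcal I .
$$
When $\|\eta\|_{\sigma_0}$ is small, $|\mathcal I|\le C_0g^{-1/2}(\mathcal P+\mathcal K)$ with $C_0$ independent of $N$. Take $\gamma_0=1/(2C_0)$, so that $J\asymp\sqrt g\,E$.

We have $\partial_sg=2\gamma g$ and $a_2=O(g\rho^2)$. Hence (2.4), (2.5) and (2.7) give
$$
\partial_s\big(g^{-1/2}(\mathcal P+\mathcal K)\big)=\gamma g^{-1/2}(\mathcal P-\mathcal K)+O(\rho J),\qquad \partial_s\mathcal I=g^{-1/2}(\mathcal K-\mathcal P)+O(\rho J).
$$
The main terms cancel in $\partial_sJ$, so that
$$
|dJ|\le CJ\,(|d\gamma|+\rho\,ds),\qquad \rho\asymp\mu\|w\|_{N-2}. \tag{4.2}
$$
The same computation around the solution $u=0$ gives the bound for $L$.

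For derivatives of order $N$, Lemma 2.2 gives $\|w\|_N^2\lesssim J\lesssim\|w\|_{N+1}^2$. Take $N=N_0$. As long as $\sup\rho+\int\rho\,ds$ is small, (4.2) gives (i), which in turn yields $\sup\rho+\int\rho\,ds\le C\delta_0$. A continuity argument and Proposition 2.3 give existence on $I$. For $N>N_0$, (i) follows from (4.2) by induction.

Applying (4.2) to the difference of two solutions gives (ii). Finally,
$$\partial_sz=\mu\,\mathcal X_{H_3\circ L(s,0)}(z)+O(\mu^2w^3),$$
with a finite loss of derivatives. This gives the first bound in (iii). Integrating, and replacing $z(s')$ by $z(s_0)$ in the quadratic term, gives the second. ∎

If $I$ is a half-line, (iii) shows that $z(s)$ has a limit in $\mathcal E$ at infinity. We call it the *profile* of $w$. By (ii), the profile determines $w$. Consequently the profile has the same momentum and the same symmetries as $w$.

## 5. States reachable at infinite gravity

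Fix $u_0\in\mathcal U$ and $T>0$. We say that $z\in\mathcal E$ is *attained along* a sequence $\mu_n\to0$ if there are $z_n\to z$ such that $\mathcal S_{\mu_n}z_n$ can be reached from $u_0$ in a time at most $T+o(1)$. Let $\mathcal C_T$ be the set of all $z$ that are attained along some sequence.

By a diagonal argument, the set attained along a given sequence is closed, and
$$
z^j\in\mathcal C_{T_j},\quad z^j\to z,\quad T_j\to T\quad\Longrightarrow\quad z\in\mathcal C_T. \tag{5.1}
$$
We write $z_k=(\eta_k,\psi_k)\in\mathbf C^2$ for the Fourier coefficients of $z$.

### 5.1. Linear operations

Let $\mathfrak G$ be the group of the maps $(\Lambda z)_k=\Lambda_{|k|}z_k$, where the matrices $\Lambda_r\in SL_2(\mathbf R)$ grow at most polynomially in $r$.

**Lemma 5.1.** *The set attained along a given sequence is invariant under $\mathfrak G$.*

*Proof.* Since this set is closed, it suffices to act on the frequencies of a single length $r$.

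Let $\Omega_r=(r\tanh hr)^{1/2}$, $c\ge0$, $\vartheta\in\mathbf R$, $S\in\pi\mathbf N/\Omega_r$ and $S'\ge S$. Take
$$
\gamma(s)=\frac{4c}S\cos(2\Omega_rs-\vartheta)\ \text{ on }[0,S],\qquad\gamma=0\ \text{ on }(S,S'].
$$
Then $\mu(S')=\mu(0)$, and $|\gamma|\le\gamma_0$ for large $S$. Use this control with $\mu(0)=\mu_n$. Its duration is $O(\mu_n^2)$. By Proposition 4.1, if $z$ is attained along $(\mu_n)$, then so is $L(S',0)z$.

At a length $r'$, identify $(\eta,\psi)\in\mathbf R^2$ with the complex number
$$Z=e^{i\Omega_{r'}s}\big(\Omega_{r'}^{-1/2}\eta+i\,\Omega_{r'}^{1/2}\psi\big).$$
The linear equation becomes $\partial_sZ=\frac\gamma2e^{2i\Omega_{r'}s}\bar Z$, and its propagator has norm at most $e^{2c}$.

Let $S\to\infty$, and integrate the oscillating terms by parts. For $r'\ne r$ the propagator on $[0,S]$ tends to the identity. For $r'=r$ it tends to the time-one map of $Z'=ce^{i\vartheta}\bar Z$. By Dirichlet's theorem on simultaneous approximation, we can choose $S'$ so that $e^{i\Omega_{r'}S'}\to1$ for every $r'$.

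Thus $L(S',0)z$ converges in $\mathcal E$ to the element obtained from $z$ by applying this time-one map at length $r$ only. In the coordinate $Z$, these maps are the positive symmetric matrices of determinant one. They generate $SL_2(\mathbf R)$. ∎

**Lemma 5.2.** *Let $\gamma$ and $\mu$ be as in Proposition 4.1.*

*(i) Suppose that $\mu(s_n)\to0$, that $\mathcal S_{\mu(s_n)}w_n$ can be reached in a time at most $T+o(1)$, and that $L(0,s_n)w_n\to z$. Then $z\in\mathcal C_T$.*

*(ii) Conversely, if $z\in\mathcal C_T$ and $\gamma=-\gamma_0$ on $(-\infty,0)$, there are such sequences with $s_n\to-\infty$.*

*Proof.* The operators $L(s_n,0)$ and their inverses are equicontinuous on $\mathcal E$. Along a subsequence, $L(s_n,0)$ converges pointwise to some $\Lambda\in\mathfrak G$.

In (i), $w_n\to\Lambda z$ along this subsequence. Thus $\Lambda z\in\mathcal C_T$, and Lemma 5.1 gives $z\in\mathcal C_T$.

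In (ii), let $z$ be attained along $(\mu_n)$, and define $s_n$ by $\mu(s_n)=\mu_n$. By Lemma 5.1, $\Lambda z$ is attained along the same sequence. This provides $w_n\to\Lambda z$, and then $L(0,s_n)w_n\to z$ along the subsequence. ∎

### 5.2. A return to finite gravity

For $|\theta|\le\gamma_0$ and $S\ge0$, take
$$
\gamma=-\gamma_0\ \text{ on }(-\infty,0),\qquad\gamma=\theta\ \text{ on }[0,S],\qquad\gamma=\gamma_0\ \text{ on }(S,\infty).
$$
The gravity comes down from infinity and goes back to infinity. Write $\mu(0)=\nu$, and set
$$
\mathcal H_{\theta,S}=\int_{\mathbf R}\frac{\mu(s)}\nu\,H_3\circ L(s,0)\,ds.
$$
This cubic form does not depend on $\nu$. The total duration is $O(\nu^2)$, and $\bar\mu=O(\nu)$.

**Lemma 5.3.** *Fix $\theta$, $S$ and $z\in\mathcal C_T$. Let $\Lambda\in\mathfrak G$ with $\sup_r|\Lambda_r|\le R$. If $\nu R$ is small enough, then $\mathcal C_{T+C\nu^2}$ contains an element of the form*
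$$
z+\nu\,\mathcal X_{\mathcal H_{\theta,S}\circ\Lambda}(z)+O(\nu^2R^4),
$$
*where the remainder has this size in every Sobolev norm.*

*Proof.* By Lemma 5.1, $\Lambda z\in\mathcal C_T$. Let $s_n$ and $w_n$ be given by Lemma 5.2(ii) for $\Lambda z$, and solve (4.1) from $s_n$ to $-s_n$. By Proposition 4.1(iii),
$$
L(0,-s_n)w(-s_n)=\Lambda z+\nu\,\mathcal X_{\mathcal H_{\theta,S}}(\Lambda z)+O(\nu^2R^3)+o(1).
$$
This sequence is bounded in $\mathcal E$, so it has a limit point. By Lemma 5.2(i), the limit point belongs to $\mathcal C_{T+C\nu^2}$. We conclude by applying the symplectic map $\Lambda^{-1}$, whose norm is at most $R$. ∎

We must now show that $\mathcal H_{\theta,S}$ couples the Fourier modes. A *triad* is a triple of nonzero vectors of $\mathcal L^*$ with $k_1+k_2+k_3=0$. We can write
$$
\mathcal H_{\theta,S}(z)=\sum_{\text{triads}}\mathsf h_{\theta,S}(z_{k_1},z_{k_2},z_{k_3}).
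$$
Here, for each triad, $\mathsf h_{\theta,S}$ is a trilinear form with real coefficients. It depends only on the three lengths $|k_i|$, and it is symmetric under simultaneous permutations of the triad and of its arguments.

Set $\lambda_i=|k_i|\tanh(h|k_i|)$ and $b_1=k_2\cdot k_3+\lambda_2\lambda_3$, and define $b_2,b_3$ cyclically. We call the triad *admissible* if
$$
D:=\sum_{\rm cyc}\lambda_1(\lambda_2+\lambda_3-\lambda_1)\,b_1\ne0.
$$

**Lemma 5.4.** *For each admissible triad there are $\theta$ and $S$ such that $\mathsf h_{\theta,S}\ne0$.*

*Proof.* We omit a common positive factor in all the trilinear forms. The form associated with $H_3$ is
$$\mathsf h_3=-\sum_{\rm cyc}b_1\,\eta_1\psi_2\psi_3.$$
Let $F$ be the form associated with $\int_0^\infty e^{-\gamma_0s/2}H_3\circ e^{sA_{\gamma_0}}\,ds$. Then
$$
\mathsf h_{\theta,S}=F^-+\int_0^Se^{-\theta s/2}\,\mathsf h_3\circ e^{sA_\theta}\,ds+e^{-\theta S/2}F\circ e^{SA_\theta},
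$$
where $F^-$ does not depend on $\theta$ or $S$.

Suppose that this vanishes for all $\theta$ and $S$. Differentiating at $S=0$, we get
$$
\mathsf h_3+\sum_i(\lambda_i\psi_i\partial_{\eta_i}-\eta_i\partial_{\psi_i})F+\frac\theta2\Big(\sum_i(\eta_i\partial_{\eta_i}-\psi_i\partial_{\psi_i})-1\Big)F=0.
$$
The coefficient of $\theta$ vanishes, so $F=\sum_{\rm cyc}c_1\psi_1\eta_2\eta_3$ for some numbers $c_i$. The other terms give
$$
c_1+c_2+c_3=0,\qquad b_1=c_2\lambda_3+c_3\lambda_2\quad\text{and cyclically.}
$$
Substituting in the definition of $D$ yields $D=2\lambda_1\lambda_2\lambda_3(c_1+c_2+c_3)=0$, a contradiction. ∎

**Lemma 5.5.** *Every collinear triad is admissible. For any triad, $(nk_1,nk_2,nk_3)$ is admissible for all large integers $n$.*

*Proof.* In the collinear case, write $k_i=\xi_ie$ with $|e|=1$, and set $t_i=\tanh(h\xi_i)$. Then
$$\lambda_1b_1=\xi_1\xi_2\xi_3(t_1+t_1t_2t_3).$$
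The addition formula for $\tanh$ gives $t_1+t_2+t_3+t_1t_2t_3=0$. Hence
$$
D=-2\xi_1\xi_2\xi_3\sum_i\xi_it_i^2.
$$
We may assume $\xi_1,\xi_2>0$. The last sum is then $\xi_1(t_1^2-t_3^2)+\xi_2(t_2^2-t_3^2)$, which is negative.

For a triad that is not collinear, as $n\to\infty$,
$$
n^{-4}D(nk_1,nk_2,nk_3)\longrightarrow\frac12\big(|k_1|+|k_2|+|k_3|\big)\prod_{\rm cyc}\big(|k_2|+|k_3|-|k_1|\big)>0.\qquad∎
$$

### 5.3. Coupling three modes

**Proposition 5.6.** *Assume (H). For every admissible triad and every $c\in\mathbf R$, the set $\mathcal C_T$ is invariant under the map*
$$z\mapsto z+c\,\mathcal X_{\mathcal V}(z),\qquad \mathcal V=\operatorname{Re}(\eta_{k_1}\eta_{k_2}\eta_{k_3}).$$

We call this map a *kick*. Up to a normalization of $c$, it adds $c\,\bar\eta_{k_2}\bar\eta_{k_3}$ to $\psi_{k_1}$, and cyclically. The contributions add up if two of the $k_i$ coincide.

*Proof.* Let $k_3$ be the longest vector of the triad. By (H) it is strictly the longest, and $|k_1|=|k_2|$ only if $k_1=k_2$.

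By Lemma 5.4 there are $\theta,S$ and $v_1,v_2,v_3\in\mathbf R^2$ with $\mathsf h_{\theta,S}(v_1,v_2,v_3)\ne0$. If $k_1=k_2$, symmetry allows us to take $v_1=v_2$. By rescaling $v_3$, we can give this number any nonzero real value.

Choose $M_i\in SL_2(\mathbf R)$ with first column $v_i$. Let $\Lambda_{|k_i|}=M_i\operatorname{diag}(R_i,R_i^{-1})$, and let $\Lambda_r$ be the identity at all other lengths. Take
$$
R_1=R_2=R,\qquad R_3=R^{3/2},\qquad\nu=R^{-7/2},\qquad R\to\infty.
$$
Then $\nu R_3\to0$, and the remainder in Lemma 5.3 is $O(\nu^2R_3^4)=O(R^{-1})$.

We sort the terms of $\nu\,\mathcal H_{\theta,S}\circ\Lambda$ according to their amplified factors $R_i\eta_{\pm k_i}$.

- The terms with at most two such factors contribute $O(\nu R_3^2)=O(R^{-1/2})$.
- The terms with three such factors, none of frequency $\pm k_3$, contribute $O(\nu R^3)=O(R^{-1/2})$.
- The other terms correspond to triads that are drawn from $\pm k_1,\pm k_2,\pm k_3$ and contain $\pm k_3$. Since $k_3$ is strictly the longest, these are the permutations of $\pm(k_1,k_2,k_3)$.

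The last terms add up to a fixed positive multiple of $\mathsf h_{\theta,S}(v_1,v_2,v_3)\,\mathcal V$. The proposition follows from Lemma 5.3 and (5.1). ∎

## 6. Proof of the main results

### 6.1. Saturation

**Lemma 6.1.** *(i) Let $\Sigma=-\Sigma$ be a subset of $\mathcal L^*\setminus\{0\}$. Suppose that whenever two entries of an admissible triad lie in $\Sigma$, so does the third. Then $\Sigma\cup\{0\}$ is a group.*

*(ii) Let $\Gamma\subset\mathcal L^*$ be a subgroup, and let $f$ be an odd map from $\Gamma$ to an abelian group, with $f(0)=0$. If $f(k_1)+f(k_2)+f(k_3)=0$ for every admissible triad in $\Gamma$, then $f$ is additive.*

*Proof.* We use Lemma 5.5.

(i) Let $k,l\in\Sigma$ with $k+l\ne0$. Collinear triads give $nk,nl\in\Sigma$ for all $n\ge1$. For large $n$, it follows that $n(k+l)$ and $(n+1)(k+l)$ lie in $\Sigma$. These two vectors are collinear, so $k+l\in\Sigma$.

(ii) Collinear triads give $f(nk)=nf(k)$. For any triad we then have $n\sum_if(k_i)=0$ for all large $n$. Hence $\sum_if(k_i)=0$. ∎

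**Proposition 6.2.** *Assume (H) and let $z\in\mathcal C_T$. Then $\mathcal C_T$ contains every $z'\in\mathcal E$ such that $\mathcal M(z')=\mathcal M(z)$ and $\operatorname{Sym}(z')\supset\operatorname{Sym}(z)$.*

*Proof.* Let $\Gamma$ be the group generated by the spectrum $\{k:z_k\ne0\}$. Since $z'$ is invariant under every translation that fixes $z$, its spectrum lies in $\Gamma$.

We use only triads in $\Gamma$, and kicks conjugated by elements of $\mathfrak G$. These operations preserve the momentum and keep the spectrum in $\Gamma$.

**Step 1: filling the spectrum.** Suppose that two entries $k_1,k_2$ of an admissible triad are in the spectrum, and that $k_3$ is not. Conjugate by an element of $\mathfrak G$ that makes $\eta_{k_1}$ and $\eta_{k_2}$ nonzero. A kick with small $c$ then adds $\pm k_3$ to the spectrum, and it changes $z$ as little as we wish.

By Lemma 6.1(i), every element of $\Gamma\setminus\{0\}$ is obtained after finitely many such steps. Perform them one after another, with sizes decreasing so fast that the sequence converges in $\mathcal E$ and no nonzero coefficient vanishes in the limit. By (5.1), we obtain elements of $\mathcal C_T$ arbitrarily close to $z$ whose spectrum is exactly $\Gamma\setminus\{0\}$.

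**Step 2: the even case.** Suppose that $\operatorname{Sym}(z)$ contains a map $x\mapsto x_0-x$. After a translation, $z$ and $z'$ are even, so their coefficients lie in $\mathbf R^2$. Step 1 preserves this property.

The group $SL_2(\mathbf R)$ is transitive on $\mathbf R^2\setminus\{0\}$. By (H), we can therefore bring any finite number of coefficients arbitrarily close to those of $z'$, leaving the others unchanged. Hence $z'\in\mathcal C_T$.

**Step 3: creating momentum in each mode.** Suppose now that $z$ is invariant under no map $x\mapsto x_0-x$. Since $\mathbf T$ is compact, this is an open condition. By Step 1 we may thus assume that the spectrum of $z$ is $\Gamma\setminus\{0\}$.

Set $m_k=\operatorname{Im}(\bar\eta_k\psi_k)$. This sequence is odd and invariant under $\mathfrak G$, and $\mathcal M(z)$ is a constant multiple of $\sum_kk\,m_k$. A kick changes $m$ into $m+te$, where
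$$
e=\sum_{i=1}^3(\delta_{k_i}-\delta_{-k_i})
$$
and $t$ is a nonzero constant times $c\operatorname{Im}(\eta_{k_1}\eta_{k_2}\eta_{k_3})$.

Call an admissible triad *active* if some element of $\mathfrak G$ makes this imaginary part nonzero. For an active triad every real $t$ can be obtained, and the conjugated kick changes $z$ by $O(t)$.

If $m_k\ne0$, then $\mathfrak G$ can give $\eta_k$ any nonzero complex value. So every admissible triad containing $k$ is active.

Suppose instead that all the $m_k$ vanish. Then $z_k=f(k)\bar z_k$ with $|f(k)|=1$, and an admissible triad is active unless $f(k_1)f(k_2)f(k_3)=1$. If none were active, Lemma 6.1(ii) would make $f$ a character of $\Gamma$, say $f(k)=e^{-ik\cdot x_0}$. Then $z$ would be invariant under $x\mapsto x_0-x$, which is excluded.

So there is always an active triad, and a small kick makes its three numbers $m_{k_i}$ nonzero. By Lemma 5.5, any two elements $k,l$ of $\Gamma\setminus\{0\}$ are joined, up to sign, by a chain of admissible triads passing through $nk$ and $nl$. A sequence of small kicks, as in Step 1, therefore gives an element of $\mathcal C_T$ with $m_k\neq0$ for all $k\in\Gamma\setminus\{0\}$. We still call it $z$.

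**Step 4: redistributing the momentum.** All admissible triads are now active. Given finitely many of them, we can reach the sequence $m+\sum_jt_je_j$ for a dense set of parameters $(t_j)$, with all entries nonzero at every step.

By Lemma 6.1(ii), the odd real functions on $\Gamma$ that annihilate all the vectors $e$ are the linear functions. So the vectors $e$ span the finitely supported odd sequences with zero momentum. These are dense among the rapidly decreasing odd sequences with zero momentum.

Hence $\mathcal C_T$ contains elements $z^j$, with spectrum in $\Gamma$, such that $m(z^j)$ vanishes nowhere on $\Gamma\setminus\{0\}$ and $m(z^j)\to m(z')$ in the space of rapidly decreasing sequences.

The form $\operatorname{Im}(\bar\eta\psi)$ on $\mathbf C^2$ is nondegenerate and indefinite. So there are $\tilde z^j$, with spectrum in $\Gamma$, such that
$$m(\tilde z^j)=m(z^j),\qquad |\tilde z_k^j-z'_k|\le C|m_k(z^j)-m_k(z')|^{1/2}.$$
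In particular $\tilde z^j\to z'$ in $\mathcal E$.

View $z_k$ as the real $2\times2$ matrix with columns $\operatorname{Re}z_k$ and $\operatorname{Im}z_k$. Its determinant is $m_k$, and $SL_2(\mathbf R)$ is transitive on the matrices with a given nonzero determinant. We can therefore replace any finite number of coefficients of $z^j$ by those of $\tilde z^j$. By (5.1), $\tilde z^j\in\mathcal C_T$, and so $z'\in\mathcal C_T$. ∎

### 6.2. End of the proof of Theorem 1.1

The set described in the theorem is closed and contains $\mathcal R_T(u_0)$. Conversely, let $u_1$ belong to it.

**Step 1: reaching $u_1$ in a short time.** Let $T'>0$. Apply Proposition 3.1 to $u_0$, with $n=N_0+2$ and $\delta$ small. Continue with $\mu(0)=g(t_1)^{-1/4}$ and $\gamma=\gamma_0$ on $[0,\infty)$.

We have $\bar\mu\|w(0)\|_{N_0+2}\le C\delta$. For small $\delta$, Proposition 4.1 gives a solution on $[0,\infty)$ such that
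$$\bar\mu\|w(s)\|_{N_0+1}\le\delta_0/2\quad\text{for all }s. \tag{6.1}$$
The total duration is at most $\delta+\sqrt\delta/\gamma_0$, which we may assume to be less than $T'$. The profile $z^0$ has the momentum and the symmetries of $u_0$. By Lemma 5.2(i), $z^0\in\mathcal C_{T'}$.

The system is reversible under $(\eta,\psi,g)(t)\mapsto(\eta,-\psi,g)(-t)$. Apply the same construction to $(\eta_1,-\psi_1)$ and reverse time. We obtain a solution $w^1$ on $(-\infty,0]$, with $\gamma=-\gamma_0$, which satisfies (6.1). It is followed by a fixed control that steers $\mathcal S_{\mu(0)}w^1(0)$ to $u_1$, and the total duration is again less than $T'$.

The profile $z^1$ of $w^1$ has the momentum and the symmetries of $u_1$. By Proposition 6.2, $z^1\in\mathcal C_{T'}$.

Lemma 5.2(ii) now gives reachable states $\mathcal S_{\mu(s_n)}w_n$ with $w_n-w^1(s_n)\to0$ in $\mathcal E$. By (6.1) and Proposition 4.1, the solutions starting from $w_n$ exist up to $s=0$. Their values there are bounded in $\mathcal E$ by (i), and they converge to $w^1(0)$ in $L^2$ by (ii). Hence they converge in $\mathcal E$.

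We then apply the fixed control and use Proposition 2.3. This shows that every neighborhood of $u_1$ can be reached from $u_0$ in a time less than $3T'$.

**Step 2: adjusting the time.** Let $\mathcal O$ be an open neighborhood of $u_1$. Choose a neighborhood $\mathcal O'$ of $u_1$ and $t_0>0$ such that, for $g=g_0$, solutions starting in $\mathcal O'$ stay in $\mathcal O$ for a time $t_0$.

Every state reachable from $u_0$ has the momentum and the symmetries of $u_0$, so Step 1 applies to it. Steer the solution into $\mathcal O'$ in less than the time remaining before $T$. Let it evolve with $g=g_0$ for a time $t_0$, or until $T$ if that comes first, and repeat. After finitely many cycles we reach time $T$ with $u(T)\in\mathcal O$.

Finally, Proposition 2.3 allows us to replace the control by a smooth positive one that equals $g_0$ near $0$ and $T$. ∎

### 6.3. Proof of Theorem 1.4

Assumption (H) was used only in Propositions 5.6 and 6.2, so it suffices to replace the latter. Under the present hypothesis, two frequencies have the same length only if they differ by changes of sign of their coordinates. For a tank state, the coefficients $z_k$ with $|k|=r$ are therefore all equal to one vector of $\mathbf R^2$. Step 2 of the proof of Proposition 6.2 then applies as soon as the spectrum has been filled.

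Consider an admissible triad with $k_1,k_2$ in the spectrum and $k_3$ outside it. Choose $\Lambda$ as in the proof of Proposition 5.6, with $v_1=v_2$ if $|k_1|=|k_2|$. This time take $R_1=R_2=R_3=R$ and $\nu=cR^{-3}$ with $c>0$.

Let $R\to\infty$. By Lemma 5.3 and (5.1), $\mathcal C_T$ is invariant under $z\mapsto z+c\,\mathcal X_{\mathcal V}(z)$. Here $\mathcal V$, restricted to tank states, is a cubic polynomial in $\eta_{k_1},\eta_{k_2},\eta_{k_3}$.

The monomial $\eta_{k_1}\eta_{k_2}\eta_{k_3}$ has a nonzero coefficient in $\mathcal V$, because all the triads with these three lengths contribute the same number $\mathsf h_{\theta,S}(v_1,v_2,v_3)$. Thus $\partial\mathcal V/\partial\eta_{k_3}$ is not identically zero on $\{\eta_{k_3}=0\}$. After applying an element of $\mathfrak G$ close to the identity, we may assume that it is nonzero at $z$. A small $c$ then adds $k_3$ to the spectrum.

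This replaces Step 1 of the proof of Proposition 6.2, and Section 6.2 applies without change. ∎

## Appendix A. Estimates for the Muskat equation

**Lemma A.1.** *Let $n\ge N_0$, and let $\eta\in C([0,\bar\tau];H^n)$ solve (3.2), with smooth data $\eta_0>-h$ of mean zero.*

*(i) The function $\eta+\tau$ is increasing in $\tau$, and $\min\eta_0\le\eta\le\max\eta_0$. Moreover $\|\nabla\eta\|_{L^\infty}\le A$ and $\|\eta(\tau)\|_0\le e^{-c\tau}\|\eta_0\|_0$.*

*(ii) If $\eta(\tau)+\tau\ge\eta_0+r$ for some $r>0$, then $\|\eta(\tau)\|_{C^j}\le C_{j,r}$ for every $j$.*

*The constants depend on $\eta_0$, but not on $\tau$ or $\bar\tau$.*

We use the boundary Harnack inequality in the following form. Let $v_1,v_2$ be harmonic in the part of a ball lying under a graph through its center. Suppose that they vanish continuously on the graph, that $v_2>0$, and that $|v_1|\le Av_2$. Then the following hold in a smaller ball, up to the graph.

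- If the graph is Lipschitz, then $v_1/v_2$ is bounded in $C^\alpha$ for some $\alpha>0$ (Jerison and Kenig [16]).
- If the graph is $C^{j,\alpha}$ with $j\ge1$, then $v_1/v_2$ is bounded in $C^{j,\alpha}$ (De Silva and Savin [12, Theorem 1.1]).

For given $d$, $j$ and $\alpha$, the bounds depend only on $A$, the radius and the corresponding norm of the graph.

*Proof.* **Step 1: first bounds.** Let $\phi$ be the harmonic extension of $\eta$, with zero normal derivative on the bottom. Set $P=\phi-y$ and $\mathbf n=(-\nabla\eta,1)$.

The maximum principle gives $G(\eta)\eta\ge0$ at a maximum of $\eta$, and $G(\eta)\eta\le0$ at a minimum. This proves the bounds on $\eta$. In particular $\eta+h\ge h_0:=\min(\eta_0+h)$.

The harmonic function $\partial_yP$ equals $-1$ on the bottom and $-a_0$ on the surface. So it is negative everywhere, and
$$
1+\partial_\tau\eta=-\mathbf n\cdot\nabla P=(1+|\nabla\eta|^2)a_0>0. \tag{A.1}
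$$

**Step 2: the slope.** For a horizontal unit vector $e$, set $W=-\partial_eP/\partial_yP$. It solves
$$\operatorname{div}\big((\partial_yP)^2\nabla W\big)=0,$$
and it equals $\zeta=\partial_e\eta$ on the surface. On the bottom, even reflection and the interior gradient estimate give
$$|W|=|\partial_e\phi|\le A_0:=C\|\eta_0\|_{L^\infty}/h_0.$$

We apply (2.1) with $\psi=\eta$. On the surface, $V=\nabla_xP$, $(1-B)\zeta=\partial_eP$ and $\operatorname{div}V=-\mathbf n\cdot\nabla\partial_yP$. Since $\partial_eP$ has zero normal derivative on the bottom, we get
$$
\partial_\tau\zeta-V\cdot\nabla\zeta=-\mathbf n\cdot\nabla\partial_eP-\zeta\,\mathbf n\cdot\nabla\partial_yP=(\partial_yP)\,\mathbf n\cdot\nabla W.
$$
If $\max\zeta>A_0$, then a maximum point of $\zeta$ is a maximum point of $W$ in the whole fluid domain. The right side is nonpositive there. Hence
$$|\nabla\eta|\le A:=\max(A_0,\|\nabla\eta_0\|_{L^\infty}),$$
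and $|W|\le A$ everywhere.

The trace theorem now gives $(G(\eta)\eta,\eta)\ge c\|\eta\|_0^2$, with $c$ independent of $\tau$. This yields the decay in $L^2$ and completes the proof of (i).

**Step 3: higher regularity.** We use the Baiocchi–Duvaut transform, as in [6]. Set $f=\eta+\tau$. Let $\tilde P(\tau,x,y)=P(\tau,x,y-\tau)$ for $\tau-h<y<f(\tau,x)$, and extend it by zero above the graph of $f$. By (A.1),
$$\Delta\tilde P=\partial_\tau f\;\delta(y-f).$$
So, in the region $y>\tau-h$, the function $U=\int_0^\tau\tilde P(\tau')\,d\tau'$ is $C^1$ and satisfies
$$
\Delta U=\mathbf 1_{\{\eta_0<y<f(\tau)\}},\qquad U=0\ \text{ for }y\ge f(\tau).
$$

Under the assumption of (ii), $\Delta U=1$ in the layer $f(\tau)-\min(r,h_0)<y<f(\tau)$. There, $\partial_eU$ and $-\partial_yU$ are harmonic, and they vanish on the upper boundary. By Steps 1 and 2, $-\partial_yU>0$ and $|\partial_eU|\le-A\,\partial_yU$.

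The quotient $-\partial_eU/\partial_yU$ is a weighted average of values of $W$, over the times at which the point lies under the graph of $f$. At the upper boundary it therefore tends to $\partial_e\eta(\tau)$.

The Lipschitz boundary Harnack inequality now bounds $\eta(\tau)$ in $C^{1,\alpha}$. The higher order inequality turns a bound in $C^{j,\alpha}$ into a bound in $C^{j+1,\alpha}$. This proves (ii) by induction. ∎
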